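\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S^{d-1}}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{The sharp range for Christ--Journ\'e commutators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be the Christ--Journ\'e commutator of order $n$ on $\R^d$, $d\ge2$, and let $1/r=\sum_{i=0}^n1/p_i>0$. We show that the sharp condition for $T$ to map $L^{p_0}\times\dots\times L^{p_n}$ into $L^r$ is
\[ \sum_{i=0}^n\Big(\frac d{p_i}-1\Big)_+<d-1, \]
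provided that $d=2$, or $n\le d$, or $r>1/2$. In the last two cases we also prove the sharp weak type estimates when equality holds. All bounds are proved for the maximal truncation. Without any restriction on $n$ and $r$, the sufficiency of the condition is equivalent to the Kakeya maximal conjecture in $\R^d$.
\end{abstract}

\maketitle

\section{Introduction}

Fix $d\ge2$ and a kernel $K\in C^1(\R^d\setminus\{0\})$ such that
\begin{equation}\label{e:K1}
|K(x)|\le C|x|^{-d},\qquad |\nabla K(x)|\le C|x|^{-d-1},
\end{equation}
\begin{equation}\label{e:K2}
\int_{R<|x|<2R}K(x)\,dx=0\qquad(R>0).
\end{equation}
Write $m_{x,y}a$ for the mean of $a$ on the segment from $x$ to $y$. For $n\ge1$ and $\vec a=(a_0,\dots,a_n)$, the Christ--Journ\'e commutator of order $n$ is
\begin{equation}\label{e:T}
T\vec a(x)={\rm p.v.}\int K(x-y)\Big(\prod_{i=1}^n m_{x,y}a_i\Big)a_0(y)\,dy .
\end{equation}
Its model on the line is the Calder\'on commutator \cite{Cal}. For $d\ge2$ the factors $m_{x,y}a_i$ have no pointwise regularity, and the usual Calder\'on--Zygmund theory does not apply.

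For bounded coefficients $a_1,\dots,a_n$, Christ and Journ\'e \cite{CJ} proved the $L^p$ bounds, $1<p<\infty$, and asked for the weak type $(1,1)$. When $n=1$ this was obtained by Grafakos and Honz\'{\i}k \cite{GH} in the plane and by Seeger \cite{S2} in all dimensions. Ding and Lai \cite{DL} added power weights in the plane, and Bhojak, Kundu and Shrivastava \cite{BKS} treated the maximal truncation. For general $n$ the weak type $(1,1)$ of $T$ is a recent theorem of Lai \cite{L2}.

Unbounded coefficients occur in the study of mixing flows \cite{HSSS}. The basic inequality is then
\begin{equation}\label{e:strong}
\|T\vec a\|_r\le C\prod_{i=0}^n\|a_i\|_{p_i},\qquad 1\le p_i\le\infty,\quad \frac1r=\sum_{i=0}^n\frac1{p_i}>0 .
\end{equation}
Seeger, Smart and Street \cite{SSS} proved it for $p_i>1$ and $r\ge1$. On the line the restriction $r\ge1$ is unnecessary, see \cite{DGY}. For $d\ge2$, C.~P.~Calder\'on \cite{CPC} and Lai \cite{L1} obtained estimates with $r<1$ for commutators built from the quotients $(A_i(x)-A_i(y))/|x-y|$, where Sobolev inequalities are available. We know of no earlier estimate with $r<1$ for \eqref{e:T}.

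Our aim is to find the exact range of \eqref{e:strong}. It is governed by the number
\[ \Delta=\sum_{i=0}^n\Big(\frac d{p_i}-1\Big)_+ . \]
Let $T^*\vec a(x)$ be the supremum over $\eps>0$ of the modulus of the integral \eqref{e:T} restricted to $|x-y|>\eps$. All inequalities are stated for bounded Borel functions of compact support, and $r$ is always as in \eqref{e:strong}.

\begin{theorem}\label{t:1}
Suppose that $d=2$, or $n\le d$, or $r>1/2$. If $\Delta<d-1$, then
\begin{equation}\label{e:max}
\|T^*\vec a\|_r\le C\prod_{i=0}^n\|a_i\|_{p_i}.
\end{equation}
Conversely, for any $d$, $n$ and $r$, if $K\ne0$ is homogeneous of degree $-d$ and \eqref{e:strong} holds, then $\Delta<d-1$.
\end{theorem}

The principal value in \eqref{e:T} is taken along $\eps=2^{-k}$. It exists everywhere for smooth inputs by \eqref{e:K2}, and hence almost everywhere in general by \eqref{e:max}. The next theorem treats the boundary of the range.

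\begin{theorem}\label{t:2}
Suppose that $n\le d$ or $r>1/2$. If $\Delta=d-1$, then
\begin{equation}\label{e:weak}
\|T^*\vec a\|_{L^{r,\infty}}\le C\prod_{p_i\ne d}\|a_i\|_{p_i}\prod_{p_i=d}\|a_i\|_{L^{d,1}} .
\end{equation}
If $K\ne0$ is homogeneous of degree $-d$, then no factor $L^{d,1}$ can be replaced by $L^{d,q}$ with $q>1$, and \eqref{e:weak} fails whenever $\Delta>d-1$.
\end{theorem}

For $n\le d$ these theorems decide all strong and weak type estimates. For example, the first order commutator satisfies \eqref{e:strong} exactly when $p_0,p_1>1$ and $r>d/(d+1)$, and it maps both $L^1\times L^{d,1}$ and $L^{d,1}\times L^1$ into $L^{d/(d+1),\infty}$. The case $p_0=1$, $p_1=\dots=p_n=\infty$ of Theorem \ref{t:2} gives the weak type $(1,1)$ for the maximal truncations of all orders.

The restriction in Theorem \ref{t:1} has a geometric reason. Let $\mathcal K_\delta u(\theta)$ be the supremum of the means of $|u|$ over tubes of length $1$, radius $\delta$ and direction $\theta$. The Kakeya maximal conjecture in $\R^d$ asserts that
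\begin{equation}\label{e:kak}
\|\mathcal K_\delta u\|_{L^d(\Sp)}\le C_\eps\delta^{-\eps}\|u\|_d\qquad(0<\delta<1,\ \eps>0).
\end{equation}

\begin{theorem}\label{t:3}
For each $d\ge2$ the following statements are equivalent.

{\rm (a)} The estimate \eqref{e:kak} holds.

{\rm (b)} The estimate \eqref{e:max} holds for all $K$, all $n$ and all exponents with $\Delta<d-1$.

{\rm (c)} For some $K\neq0$ homogeneous of degree $-d$ and infinitely many $n$, the estimate \eqref{e:strong} holds with $p_0=\infty$ and $p_1=\dots=p_n=d$.
\end{theorem}

Thus for $d\ge3$, $n>d$ and $r\le1/2$ our strong type result is conditional on \eqref{e:kak}. The boundary case $\Delta=d-1$ with $n>d$ and $r\le1/2$ is left open, also in the plane.

The proofs write each dyadic piece of $T$ as an integral over lines, in which the $n+1$ inputs and the dual function play the same role. The central estimate allows any one of these functions to be in $L^1$ and any $d$ others to be in $L^{d,1}$. At a single scale it reduces to an inequality on rays, as in Christ's work on the $k$-plane transform \cite{Ch}. The difficulty is to sum over the scales, because that inequality leaves no room in the exponents. We show that the large values of an $L^{d,1}$ function contribute little along the rays issuing from most Whitney cubes (Lemma \ref{l:tall}).

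Several of the tools are borrowed. The microlocal decomposition is due to Seeger \cite{S1,S2}. Lemma \ref{l:micro} is modelled on Lai's square estimate for bounded functions \cite[Lemma 5.1]{L2}. To allow unbounded functions we discard cubes whose tubes overlap too much, in the spirit of \cite{CR}. The norms attached to a family of stopping cubes follow \cite{CCDO}. Ordering cubes by generations to handle truncations is an idea used in \cite{KL}. Mixed norm estimates like those of Section 4 go back to \cite{CDR}.

Section 2 derives Theorems \ref{t:1} and \ref{t:2} from three key lemmas, except for the case $d=2$, $r\le1/2$ of \eqref{e:max}. The lemmas are proved in Section 3. Section 4 contains the proof of Theorem \ref{t:3} and of that remaining case. We write $A\lesssim B$ for $A\le CB$. The constants $C,c>0$ depend only on $d$, $n$, the exponents and the kernel bounds, and $M$ is the Hardy--Littlewood maximal operator.

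\section{Proofs of Theorem \ref{t:1} and Theorem \ref{t:2}}

\subsection{Reduction to integrals over lines}
Call a sequence $(K_j)_{j\in\Z}$ of $C^1$ functions \emph{admissible} if only finitely many terms are nonzero and
\[ \supp K_j\subset\{2^{j-3}\le|z|\le2^j\},\qquad |K_j|+2^j|\nabla K_j|\lesssim2^{-jd},\qquad \int K_j=0 . \]
Let $T_j$ be the operator \eqref{e:T} with kernel $K_j$, and put
\[ T_\sharp\vec a=\sup_k\Big|\sum_{j\ge k}T_j\vec a\Big| . \]
It suffices to estimate $T_\sharp$ uniformly over admissible sequences. Indeed, let $\phi(z)=\Phi(|z|)-\Phi(2|z|)$, where $\Phi$ is smooth, nonincreasing, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. The kernels $K_j=\phi(2^{-j}\cdot)K$ have mean zero by \eqref{e:K2}. A sharp truncation of $K$ differs from some $\sum_{j\ge k}K_j$ by at most $C(\phi_k+\phi_{k+1})$, where $\phi_k=2^{-kd}\phi(2^{-k}\cdot)$. The kernel $\phi_k=\sum_{j>k}(\phi_{j-1}-\phi_j)$ is again a sum of the same kind, and we apply it to the functions $|a_i|$. Fatou's lemma reduces both series to finite ones.

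We use the following result as a black box. It applies uniformly to the sums $\sum_{k\le j\le k'}K_j$.

\begin{thma}[Christ and Journ\'e \cite{CJ}]
Let $K$ be an integrable kernel satisfying \eqref{e:K1} and $\|\widehat K\|_\infty\le C$. Then $\|T\vec a\|_2\lesssim\|a_0\|_2\prod_{i\ge1}\|a_i\|_\infty$, with a constant independent of $\|K\|_1$.
\end{thma}

Introduce a dual function $a_{n+1}$ and the form $\Lambda_j(a_0,\dots,a_{n+1})=\int a_{n+1}T_j\vec a$. For $\theta\in\Sp$ and $\tau\in\R^{n+2}$ set
\[ k_{j,\theta}(\tau)=K_j(\rho\theta)\rho^{d-1-n}\prod_{l=1}^n\one_{\{\tau_0<\tau_l<\tau_{n+1}\}},\qquad \rho=\tau_{n+1}-\tau_0 . \]
This function is unchanged when a constant is added to all the $\tau_l$. Polar coordinates therefore give $\Lambda_j=\int a_iT_j^i$ for every $0\le i\le n+1$, where
\[ T_j^i(y)=\int_{\Sp}\int_{\{\tau_i=0\}}k_{j,\theta}(\tau)\prod_{l\ne i}a_l(y+\tau_l\theta)\,d\tau\,d\theta . \]
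In particular $T_j^{n+1}=T_j\vec a$. The function $k_{j,\theta}$ vanishes unless all $|\tau_l-\tau_i|\le2^j$, and its total variation in each variable is $O(2^{-j(n+1)})$. Define
\[ X_ju(y,\theta)=\sup_{|\rho|\le2^j}2^{-j}\Big|\int_0^\rho u(y+\tau\theta)\,d\tau\Big| . \]
For any $l\ne i$, integration by parts in $\tau_l$ yields
\begin{equation}\label{e:line}
|T_j^i(y)|\lesssim\int_{\Sp}X_ja_l(y,\theta)\prod_{m\ne i,l}X_j|a_m|(y,\theta)\,d\theta .
\end{equation}

\subsection{A local estimate}
For a cube $Q$ and $0<t\le1$ we use the normalized $L^{1/t,1}$ norm
\[ \av u_{t,Q}=\int_0^\infty\Big(\frac{|Q\cap\{|u|>\lambda\}|}{|Q|}\Big)^td\lambda, \]
and we put $\av u_{0,Q}=\|u\|_{L^\infty(Q)}$. This quantity is nonincreasing in $t$. For $t>0$ it dominates the $L^{1/t}$ mean of $u$ on $Q$, and it is at most a constant times the $L^q$ mean if $q>1/t$. Let $M_tu(x)$ be the supremum of $\av u_{t,Q}$ over open cubes containing $x$. Then
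\begin{equation}\label{e:Mt}
M_t:L^{1/t,1}\to L^{1/t,\infty},\qquad M_t:L^p\to L^p\quad(p>1/t).
\end{equation}
The first bound follows from the Vitali lemma and Minkowski's inequality, and the second from the comparison with $L^q$ means.

An open set $O$ of finite measure is a disjoint union of dyadic Whitney cubes $L$, whose side lengths satisfy
\[ \sqrt d\,\ell(L)\le\dist(L,O^c)\le4\sqrt d\,\ell(L). \]
In this subsection and in Section 3 we fix the following data:
\begin{itemize}
\item a dyadic cube $Q_0$ of side $1$;
\item an open set $O$ with $|O|\le1/2$, and its Whitney cubes $L$;
\item a measurable function $\kappa:\R^d\to\Z$ such that $2^\kappa>\ell(L)$ on each $L$.
\end{itemize}
The functions $a_0,\dots,a_n$ are supported in $3Q_0$, and $a_{n+1}$ is supported in $Q_0$. Define
\[ \|u\|_{[t]}=\max\Big\{\|u\|_{L^\infty(O^c)},\ \sup_L\av u_{t,L}\Big\},\qquad
\Lambda=\sum_{j\le0}\Lambda_j\big(a_0,\dots,a_n,a_{n+1}\one_{\{\kappa\le j\}}\big), \]
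and
\[ \mathcal P=\Big\{\vec t\in[0,1]^{n+2}:\ \sum_i(dt_i-1)_+\le d-1,\ \ \sum_it_i\le2\Big\}. \]

\begin{lemma}\label{l:local}
If $\vec t\in\mathcal P$, then $|\Lambda|\lesssim\prod_{i=0}^{n+1}\|a_i\|_{[t_i]}$.
\end{lemma}

We first record the estimates at a single scale. If $\|u\|_{[1/d]}\le1$, $y\in L$ and $\rho\ge\ell(L)/4$, then
\begin{equation}\label{e:ray}
\int_{B(y,\rho)}|u|^d\lesssim\rho^d,\qquad
\Big\|\int_{-\rho}^\rho|u(y+\tau\theta)|\,d\tau\Big\|_{L^d(d\theta)}\lesssim\rho .
\end{equation}
The first bound holds because the Whitney cubes that meet $B(y,\rho)$ lie in $B(y,C\rho)$. For the second, note that $|A|^d\le d\int_A\tau^{d-1}d\tau$ for $A\subset(0,\infty)$. Applied to the level sets of $u$, this bounds the contribution of $|\tau|\le\ell(L)/4$ by $C\|u\one_{B(y,\ell(L)/4)}\|_{L^{d,1}}$. This is $O(\ell(L))$, since the ball is covered by boundedly many Whitney cubes comparable to $L$. Each remaining dyadic range $|\tau|\sim\rho'$ contributes $O(\rho')$, by H\"older's inequality and the first bound.

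Lemma \ref{l: local} rests on three lemmas, which are proved in Section 3.\label{l: local}

\begin{lemma}\label{l:bounded}
If $|a_i|\le1$ for all $i$, then $|\Lambda|\lesssim1$.
\end{lemma}

For the other two, fix an integer $s\ge-2$ and define $j(L)$ by $2^{j(L)}=2^s\ell(L)$. Fix $0\le i\le n+1$ and functions $b_L$ with
\begin{equation}\label{e:atom}
\supp b_L\subset L,\qquad \int b_L=0,\qquad \|b_L\|_1\le2|L| .
\end{equation}
Let $\Lambda^s$ be the sum, over all $L$ with $j(L)\le0$, of the forms
\[ \Lambda_{j(L)}\big(a_0,\dots,a_n,a_{n+1}\one_{\{\kappa\le j(L)\}}\big) \]
with the whole entry of index $i$ replaced by $b_L$.

\begin{lemma}\label{l:cancel}
If $|a_l|\le1$ for all $l\ne i$, then $|\Lambda^s|\lesssim2^{-cs}$.
\end{lemma}

\begin{lemma}\label{l:tall}
Let $0<\eps<1$. Suppose that $u$ is supported in $3Q_0$ and $\|u\|_{[1/d]}\le1$, and put $v=|u|\one_{\{|u|>2^{\eps s}\}}$. Then, for some $c_\eps>0$,
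\[ \sum_L|L|\sup_{y\in L}\|X_{j(L)}v(y,\cdot)\|_{L^d(\Sp)}\le C_\eps2^{-c_\eps s}. \]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l:local}]
Normalize $\|a_l\|_{[t_l]}\le1$ for all $l$. Let $\mathcal V$ be the set of vectors with one entry $1$, at most $d$ entries $1/d$, and all other entries $0$.

\emph{Step 1: $\vec t\in\mathcal V$.} Let $t_i=1$ and $J=\{l:t_l=1/d\}$. We argue by induction on $|J|$, for all $\kappa$ at once. Let $\E$ be the operator that replaces a function by its mean on each $L$ and leaves it unchanged off $O$.

Suppose first that $i\le n$. Write $a_i=\E a_i+\sum_Lb_L$, so that $|\E a_i|\le1$ and \eqref{e:atom} holds. The contribution of $\E a_i$ is bounded by Lemma \ref{l:bounded} if $J$ is empty. Otherwise choose $l\in J$, use $\|a_l\|_{[1]}\le1$, and apply the induction hypothesis.

If $b_L$ contributes to the term of index $j$, there is a point $x$ with $\kappa(x)\le j$ and $\dist(x,L)\le2^j$. Then $\dist(x,O^c)\le5\sqrt d\,2^j$, and so $\ell(L)\le4\cdot2^j$. Hence the functions $b_L$ contribute $\sum_{s\ge-2}\Lambda^s$.

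If $i=n+1$, decompose $h_j=a_{n+1}\one_{\{\kappa\le j\}}$ in the same way for each $j$. The parts with mean zero give $\sum_{s\ge1}\Lambda^s$, with $b_L$ now depending on $s$. On $L$ we have
\[ \E h_j=\sum_{k\le j}c_{L,k},\qquad c_{L,k}=\frac1{|L|}\int_{L\cap\{\kappa=k\}}a_{n+1},\qquad \sum_k|c_{L,k}|\le1 . \]
On each $L$, choose $(h',\kappa')=(\sgn c_{L,k},k)$ with probability $|c_{L,k}|$, and $(h',\kappa')=(0,\kappa)$ with the remaining probability. Off $O$ put $(h',\kappa')=(a_{n+1},\kappa)$. Then $|h'|\le1$, the function $\kappa'$ satisfies the condition imposed on $\kappa$, and $\E h_j$ is the expectation of $h'\one_{\{\kappa'\le j\}}$ for all $j$. So the functions $\E h_j$ are handled as $\E a_i$ was.

It remains to estimate $\Lambda^s$. For $l\in J$ write $a_l=a_l'+a_l''$, where $a_l'=a_l\one_{\{|a_l|\le2^{\eps s}\}}$. The term containing only the $a_l'$ is $O(2^{d\eps s-cs})$ by Lemma \ref{l:cancel}, and we fix $\eps$ so small that $d\eps<c/2$.

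Every other term contains some $a_l''$. Apply \eqref{e:line} and H\"older's inequality on the sphere, which is possible since $|J|\le d$. Bound the other factors with index in $J$ by \eqref{e:ray}. The term is then at most
\[ C\sum_L|L|\sup_{y\in L}\big\|X_{j(L)}|a_l''|(y,\cdot)\big\|_{L^d(\Sp)}\lesssim2^{-c_\eps s} \]
by Lemma \ref{l:tall}. Thus $\sum_s|\Lambda^s|\lesssim1$.

\emph{Step 2: $\vec t\in\mathcal P$.} Any $m\geq1$ entries of $\vec t$ have sum at most $\min\{2,1+(m-1)/d\}$. If $w$ has nonnegative entries, ordering them and summing by parts gives $w\cdot\vec t\le\max_{v\in\mathcal V}w\cdot v$. By the separation theorem, $\vec t$ is entrywise at most some point of the convex hull of $\mathcal V$. The norms are nonincreasing in $t$, so we may assume that $\vec t$ lies in this hull. By dominated convergence we may also assume that the $a_l$ vanish on all but finitely many $L$.

On each $L$ write $a_l=\int_0^\infty\sgn(a_l)\one_{\{|a_l|>\lambda\}}d\lambda$. Since $\av{a_l}_{t_l,L}\le1$, this represents $a_l$ as an average of functions $u_l(t_l)$, where
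\[ u_l(z)=a_l\one_{O^c}+\sum_L\Big(\frac{|E_L|}{|L|}\Big)^{-z}\sgn(a_l)\one_{E_L},\qquad E_L\subset L, \]
and null sets $E_L$ are omitted. We have $\|u_l(z)\|_{[\operatorname{Re}z]}\le1$.

The value of $\Lambda$ at $u_0(z_0),\dots,u_{n+1}(z_{n+1})$ is a finite exponential sum in $\vec z$. By Step 1 it is $O(1)$ when $\operatorname{Re}\vec z\in\mathcal V$. The three lines theorem extends this bound to the convex hull. Averaging finishes the proof.
\end{proof}

A family $\mathcal S$ of cubes is \emph{sparse} if its members $Q$ contain pairwise disjoint sets of measure at least $|Q|/2$.

\begin{lemma}\label{l:sparse}
Let $\vec t\in\mathcal P$. For all bounded functions $a_0,\dots,a_{n+1}$ of compact support there is a sparse family $\mathcal S$ such that
\[ \int|a_{n+1}|\,T_\sharp\vec a\lesssim\sum_{Q\in\mathcal S}|Q|\prod_{i=0}^{n+1}\av{a_i}_{t_i,3Q}. \]
\end{lemma}

\begin{proof}
For a dyadic cube $Q$, let $T_Q$ be $\one_Q$ times the function $T_\sharp\vec a$ formed with the scales $2^j\le\ell(Q)$ only. It depends only on the functions $a_i\one_{3Q}$. Put
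\[ O=\bigcup_i\big\{M_{t_i}(a_i\one_{3Q})>C\av{a_i}_{t_i,3Q}\big\}. \]
By \eqref{e:Mt}, $|O|\le|Q|/2$ for large $C$. A fixed dilate of each Whitney cube meets $O^c$, so $\|a_i\one_{3Q}\|_{[t_i]}\lesssim\av{a_i}_{t_i,3Q}$.

On a Whitney cube $L\subset Q$, the function $T_Q$ is at most $T_L$ plus the supremum defining $T_Q$ restricted to $2^k>\ell(L)$. Linearize this supremum, and the full supremum off $O$, by a function $\kappa$. After a dyadic dilation, Lemma \ref{l:local} gives
\[ \int|a_{n+1}|T_Q\le C|Q|\prod_i\av{a_i}_{t_i,3Q}+\sum_{L\subset Q}\int|a_{n+1}|T_L . \]
Cover the support of $a_{n+1}$ by disjoint large dyadic cubes and iterate. The iteration stops because there are only finitely many scales, and the resulting cubes form a sparse family.
\end{proof}

\subsection{The strong type estimate for $r>1/2$}\label{s:strong}
Let $\Delta<d-1$, so that all $p_i>1$. Since $d/r-(n+1)\le\Delta$, the assumption $n\le d$ implies $r>1/2$. For $i\le n$ choose $t_i$ slightly larger than $1/p_i$, with $t_i=0$ if $p_i=\infty$. By \eqref{e:Mt}, the function $G=\prod_{i\le n}M_{t_i}a_i$ satisfies $\|G\|_r\lesssim\prod_i\|a_i\|_{p_i}$.

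If $r>1$, take $t_{n+1}$ slightly larger than $1-1/r$. Then all $t_i\le1$ and $\sum t_i\le1+1/d$, so $\vec t\in\mathcal P$. The sparse sum is at most $C\int G\,M_{t_{n+1}}a_{n+1}$, and duality gives the result.

If $1/2<r\le1$, take $t_{n+1}=0$, so that again $\vec t\in\mathcal P$. We may assume that $G>0$. Apply Lemma \ref{l:sparse} with $a_{n+1}=G^{r-1}\one_B$, where $B$ is any ball:
\[ \int_BG^{r-1}T_\sharp\vec a\lesssim\sum_{Q\in\mathcal S}|Q|\inf_QG^r\lesssim\int G^r . \]
By H\"older's inequality,
\[ \int(T_\sharp\vec a)^r\le\Big(\int G^{r-1}T_\sharp\vec a\Big)^r\Big(\int G^r\Big)^{1-r}\lesssim\int G^r . \]
This proves \eqref{e:max} for $r>1/2$.

\subsection{The weak type estimate}
Let $\Delta=d-1$ and $I=\{i\le n:p_i<d\}$. Then
\[ \sigma:=\sum_{i\in I}\frac1{p_i}=1+\frac{|I|-1}d . \]
For $i\le n$ outside $I$, put $t_i=1/p_i$ if $p_i\in\{d,\infty\}$, and choose $t_i\in(1/p_i,1/d)$ otherwise. We can arrange that $\sigma+\sum_{i\notin I}t_i\le2$. This is clear if $r>1/2$. If $n\le d$ and $r\le1/2$, then $r=1/2$ and all $p_i\le d$, so no choice is needed.

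Normalize the norms on the right of \eqref{e:weak} to be $1$. By dyadic dilation, it suffices to show that every bounded set $F$ with $1\le|F|<2^d$ has a subset $F'$ with $|F'|\ge|F|/2$ and $\int_{F'}T_\sharp\vec a\lesssim1$. Let
\[ O=\bigcup_{i\in I}\{M(|a_i|^{p_i})>C\}\cup\bigcup_{i\notin I}\{M_{t_i}a_i>C\}, \]
with $C$ so large that $|O|\le1/2$. Put $F'=F\setminus O$ and $a_{n+1}=\one_{F'}$. In Lemma \ref{l:sparse}, only cubes with $|3Q\setminus O|>0$ now contribute. For these cubes $\av{a_i}_{t_i,3Q}\lesssim1$ when $i\notin I$.

\emph{Case 1: $|I|=1$.} For $i\in I$ we have $p_i=1$, and we take $t_i=1$. Take $t_{n+1}=0$ if $r<1$, and $t_{n+1}=1/d$ if $r=1$. Then $\vec t\in\mathcal P$. By \eqref{e:Mt}, the function $G=\prod_{i\le n+1}M_{t_i}a_i$ has bounded $L^{\rho,\infty}$ norm, where $\rho=r$ if $r<1$ and $\rho=d/(d+1)$ if $r=1$. Since $\rho<1$, the sparse sum is at most $C\int\min\{G,C\}\lesssim1$.

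\emph{Case 2: $|I|\ge2$.} Now $\sigma>1$, and $1<p_i<d$ for $i\in I$. For these $i$ we write $a_i=\sum_{k\ge0}a_{i,k}$ as follows. Partition each Whitney cube $L$ into sets of measure $2^{-k-1}|L|$, $k\ge0$, in increasing order of $|a_i|$. Let $a_{i,k}$ be the restriction of $a_i$ to the $k$th sets. On $L$ put
\[ c_{i,k}=2^{-k/p_i}(a_i\one_L)^*(2^{-k-1}|L|), \]
where $*$ denotes the decreasing rearrangement. Off $O$ put $a_{i,0}=a_i$ and $c_{i,0}=|a_i|$, and let the other terms vanish. Then
\[ |a_{i,k}|\le2^{k/p_i}c_{i,k},\qquad c_{i,k}\lesssim1,\qquad \sum_k\|c_{i,k}\|_{p_i}^{p_i}\lesssim1 . \]
With $q_i=\sigma p_i$, it follows that
\begin{equation}\label{e:c}
\sum_k\|c_{i,k}\|_{q_i}^{q_i}\lesssim1,\qquad \sum_{i\in I}\frac1{q_i}=1 .
\end{equation}
If $3Q$ meets $O^c$, the Whitney cubes that meet $3Q$ lie in $CQ$. Hence
\[ |3Q\cap\{|a_{i,k}|>2^{k/p_i}\lambda\}|\le2^{-k}|CQ\cap\{c_{i,k}>\lambda\}|, \]
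and so
\begin{equation}\label{e:atomav}
\av{a_{i,k}}_{t,3Q}\lesssim2^{k(1/p_i-t)}\av{c_{i,k}}_{t,CQ}.
\end{equation}

Fix $\eps>0$ such that $\max\{1/d,1/q_i\}<1/p_i-\eps$ and $1/p_i+\eps<1$ for $i\in I$. Given $(k_i)_{i\in I}$, start from $t_i=1/p_i$. Add $\eps$ at one index where $k_i$ is largest, and subtract $\eps$ at another index where $k_i$ is smallest. With $t_{n+1}=0$ we have $\vec t\in\mathcal P$. By Lemma \ref{l:sparse}, \eqref{e:atomav} and \eqref{e:Mt}, the functions $a_{i,k_i}$ contribute to $\int_{F'}T_\sharp\vec a$ at most
\[ C2^{-\eps(\max k_i-\min k_i)}\int\prod_{i\in I}M_{t_i}c_{i,k_i}
\lesssim2^{-\eps(\max k_i-\min k_i)}\prod_{i\in I}\|c_{i,k_i}\|_{q_i}. \]
Sum first with the differences $k_i-k_l$ fixed, using \eqref{e:c} and H\"older's inequality. The remaining sum over the differences converges. This proves \eqref{e:weak}.

\subsection{Necessity}\label{s:nec}
Let $K\ne0$ be homogeneous of degree $-d$. After multiplication by a constant, $\operatorname{Re}K(z)\ge|z|^{-d}$ on a narrow open circular cone $\Gamma$. Let $\Gamma'$ have the same axis and half the aperture.

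Take a large constant $C_0$ and $x\in\Gamma'$ with $|x|\ge2C_0$. Let $\Theta_x$ be the set of directions of the rays from $x$ that meet $B(0,2)$, so that $|\Theta_x|\sim|x|^{1-d}$. For $\theta\in\Theta_x$, let $\gamma_\theta$ be the part of the ray between $x$ and its exit from $B(0,C_0)$. Let $\gamma'_\theta$ be the next part, of length $|x|$. For large $C_0$ we have $\gamma'_\theta\subset-\Gamma$.

Suppose that all $a_i\ge0$ and that $a_0$ vanishes off $-\Gamma$. Then the integrand in \eqref{e:T} has nonnegative real part, and polar coordinates give
\begin{equation}\label{e:lower}
|T\vec a(x)|\gtrsim|x|^{-n-1}\int_{\Theta_x}\Big(\int_{\gamma'_\theta}a_0\Big)\prod_{i=1}^n\Big(\int_{\gamma_\theta}a_i\Big)d\theta .
\end{equation}
In the examples below, $a_0$ is always multiplied by $\one_{-\Gamma}$.

Let $\Delta\ge d-1$, let $I=\{i:p_i<d\}$, and let $R$ be large. Take
\[ a_i=\one_{B(0,2C_0)}\quad(i\in I),\qquad a_i(z)=|z|^{-d/p_i}\one_{\{1\le|z|\le4R\}}\quad(i\notin I). \]
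By \eqref{e:lower},
\[ |T\vec a(x)|\gtrsim|x|^{\Delta-(d-1)-d/r}\qquad(x\in\Gamma',\ 2C_0\le|x|\le R). \]
Thus $\|T\vec a\|_r\gtrsim(\log R)^{1/r}$, whereas $\prod_i\|a_i\|_{p_i}\lesssim\prod_{i\notin I}(\log R)^{1/p_i}$. Since $I$ is nonempty, \eqref{e:strong} fails. If $\Delta>d-1$, the $L^{r,\infty}$ norm grows like a power of $R$, so \eqref{e:weak} fails too.

Finally let $\Delta=d-1$ and $p_l=d$. Keep $a_i$ for $i\in I\cup\{l\}$, and replace the other $a_i$ by $R^{-d/p_i}\one_{B(0,4R)}$. For $x\in\Gamma'$ with $R/2\le|x|\le R$, the integral of $a_l$ in \eqref{e:lower} is at least $c\log R$. Hence $\|T\vec a\|_{L^{r,\infty}}\gtrsim\log R$. On the other hand $\|a_l\|_{L^{d,q}}\lesssim(\log R)^{1/q}$, and the other norms are bounded. This proves the sharpness statements in Theorems \ref{t:1} and \ref{t:2}.

\section{Proofs of Lemmas \ref{l:bounded}, \ref{l:cancel} and \ref{l:tall}}

Fix a Schwartz function $\varphi$ such that $\widehat\varphi=1$ on $B(0,1)$ and $\widehat\varphi=0$ off $B(0,2)$. Let $P_\rho$ be the Fourier multiplier with symbol $\widehat\varphi(\rho\xi)$.

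\subsection{Proof of Lemma \ref{l:bounded}}
We begin with a smoothing estimate:
\begin{equation}\label{e:smooth}
\int_{\R^d}\int_{\Sp}(X_ju)^2\,d\theta\,dy\lesssim\int|\widehat u(\xi)|^2(1+2^j|\xi|)^{-1/2}d\xi .
\end{equation}
To prove it, assume $j=0$ and let $\psi\in C_c^\infty(\R)$ equal $1$ on $[-1,1]$. Indicators of subintervals of $[-1,1]$ are bounded in $H^{1/4}(\R)$. Hence $X_0u(y,\theta)$ is at most a constant times the $H^{-1/4}$ norm of $\tau\mapsto\psi(\tau)u(y+\tau\theta)$. Plancherel's theorem gives
\[ \int X_0u(y,\theta)^2dy\lesssim\int|\widehat u(\xi)|^2(1+|\theta\cdot\xi|)^{-1/2}d\xi, \]
and integration in $\theta$ gives \eqref{e:smooth}.

Let $\E_k$ be the averaging operator over dyadic cubes of side $2^k$, and write $U_j=T_j\vec a$. For $k\le0$,
\[ \Big|\sum_{k\le j\le0}U_j\Big|\le\Big|\E_k\sum_{j\le0}U_j\Big|+\Big|\E_k\sum_{j<k}U_j\Big|+\sum_{s\ge0}\Big(\sum_j|(1-\E_{j-s})U_j|^2\Big)^{1/2}. \]
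By Theorem A, the supremum over $k$ of the first term has bounded $L^2$ norm. The second term is $O(1)$, by Theorem A applied to $a_0\one_{3Q}$ for each dyadic cube $Q$ of side $2^k$.

For the third term, fix $s$ and put $P=P_{2^{j-s/2}}$ and $V_j=T_j(Pa_0,\dots,Pa_n)$. By \eqref{e:line},
\[ |U_j-V_j|\lesssim\sum_l\int_{\Sp}X_j(a_l-Pa_l)\,d\theta . \]
Since $\|a_l\|_2\lesssim1$, \eqref{e:smooth} shows that $\sum_j\|U_j-V_j\|_2^2\lesssim2^{-s/4}$. The operator $T_j$ commutes with translations, so $\|\nabla V_j\|_2\lesssim\sum_l\|\nabla Pa_l\|_2$. By Poincar\'e's inequality and Plancherel's theorem,
\[ \sum_j\|(1-\E_{j-s})V_j\|_2^2\lesssim\sum_l\sum_j2^{2(j-s)}\|\nabla P_{2^{j-s/2}}a_l\|_2^2\lesssim2^{-s}. \]
The third term therefore has bounded $L^2$ norm. Integrating over $Q_0$ proves the lemma. \qed

\subsection{An estimate along rays}
Put $N=2d(d+2)+1$. Let $0<\eta\le1/4$, and suppose that $2^{-s}\le\eta^N$. For a Whitney cube $L$, write $j=j(L)$ and $P_L=P_{\eta^N2^j}$, and define
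\[ Y_Lu(y,\theta)=\sup_\chi\Big|\int\chi(\tau)u(y+2^j\tau\theta)\,d\tau\Big| . \]
Here $\chi$ runs over the Lipschitz functions supported in $\{\eta\le|\tau|\le2\}$ with $|\chi|\le1$ and $|\chi'|\le1/\eta$.

\begin{lemma}\label{l:micro}
There is a family $\mathcal G$ of Whitney cubes with $\sum_{L\notin\mathcal G}|L|\lesssim\eta$ such that, for $2\le p<\infty$ and all $u\in L^p$,
\[ \sum_{L\in\mathcal G}|L|\sup_{y\in L}\int_{\Sp}Y_L(u-P_Lu)(y,\theta)^p\,d\theta\lesssim\eta\|u\|_p^p . \]
\end{lemma}

\begin{proof}
Let $\delta=\eta^{2d}$. Choose a maximal $\delta$-separated set of points $\nu\in\Sp$, and partition the sphere into sets $S_\nu$ lying within distance $\delta$ of $\nu$.

Let $R_{L,\nu}$ be a box with the same center as $L$, with side $C2^j$ in direction $\nu$ and with the other sides $C\delta2^j$. For each $\nu$ we use one fixed frame. Since $\ell(L)\le\delta2^j$, we can choose $C$ so that $R_{L,\nu}$ contains all points $y+2^j\tau\theta$ with $y\in L$, $|\tau|\le2$ and $\theta\in S_\nu$.

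\emph{Choice of $\mathcal G$.} Put
\[ W_\nu=\sum_L\frac{|L|}{|R_{L,\nu}|}\one_{3R_{L,\nu}} . \]
For fixed $\nu$ these boxes are homothetic. The maximal operator $M^\nu$ over all boxes of that shape is conjugate to the maximal operator over cubes by a linear map. For $g\ge0$,
\[ \int W_\nu g\lesssim\sum_L|L|\inf_LM^\nu g\le\int_OM^\nu g\lesssim\|g\|_{(2d)'} . \]
Thus $\|W_\nu\|_{2d}\lesssim1$. Let $\mathcal G$ consist of the cubes $L$ with $\inf_LW_\nu\le\delta^{-1/2}$ for every $\nu$. By Chebyshev's inequality, the other cubes have total measure $O(\delta^{1-d}\delta^d)=O(\eta)$. Moreover,
\begin{equation}\label{e:overlap}
\sum_{L\in\mathcal G}\frac{|L|}{|R_{L,\nu}|}\one_{R_{L,\nu}}\le\delta^{-1/2}.
\end{equation}
To see this, take finitely many $L\in\mathcal G$ whose boxes share a point, and let $L'$ be a smallest one. Then $L'\subset3R_{L,\nu}$ for each of them, so their contribution is at most $\inf_{L'}W_\nu$.

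\emph{The case $p=2$.} We may assume that the sum is finite and that $u$ is a Schwartz function. Let $\beta\in C_c^\infty(-3,3)$ equal $1$ on $[-2,2]$, and let $G_\nu$ be the multiplier with symbol $g_\nu(\xi)=\beta(\nu\cdot\xi/(\delta|\xi|))$.

Fix $L$ and $\theta\in S_\nu$, and write $\rho=\eta^N2^j$. On the support of $1-g_\nu$ we have $|\theta\cdot\xi|\ge\delta|\xi|$. Hence
\[ (1-G_\nu)(1-P_L)u=\theta\cdot\nabla V,\qquad
\widehat V(\xi)=\frac{(1-g_\nu(\xi))(1-\widehat\varphi(\rho\xi))}{i\theta\cdot\xi}\,\widehat u(\xi). \]
The derivatives of order $m$ of the last symbol are $O((\delta|\xi|)^{-1-m})$. Its smooth dyadic part on $|\xi|\sim\lambda$ therefore has a kernel bounded by
\[ C(\delta\lambda)^{-1}\lambda^d(1+\delta\lambda|z|)^{-d-1}. \]
Summing over dyadic $\lambda\gtrsim1/\rho$ gives $|V|\lesssim\delta^{-d-1}\rho Mu=\delta\eta2^jMu$. We also have $|(1-P_L)G_\nu u|\lesssim MG_\nu u$. Integrating by parts in the term with $V$, we obtain
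\[ Y_L(u-P_Lu)(y,\theta)\lesssim\int_{\eta\le|\tau|\le2}H_\nu(y+2^j\tau\theta)\,d\tau,\qquad H_\nu=MG_\nu u+\delta Mu . \]
For $y\in L$, the Cauchy--Schwarz inequality and polar coordinates now give
\[ \int_{S_\nu}Y_L(u-P_Lu)(y,\theta)^2d\theta\lesssim\frac{\eta^{1-d}\delta^{d-1}}{|R_{L,\nu}|}\int_{R_{L,\nu}}H_\nu^2 . \]
Each $\xi\ne0$ lies in the support of $O(\delta^{2-d})$ of the $g_\nu$, so $\delta^{d-1}\sum_\nu\|H_\nu\|_2^2\lesssim\delta\|u\|_2^2$. By \eqref{e:overlap}, the sum in the lemma is at most
\[ C\eta^{1-d}\delta^{1/2}\|u\|_2^2=C\eta\|u\|_2^2 . \]

\emph{The case $p>2$.} Fix arbitrary points $y_L\in L$. The map $u\mapsto Y_L(u-P_Lu)(y_L,\theta)$ is sublinear and bounded on $L^\infty$. We regard its values as functions of $(L,\theta)$, where $L$ has mass $|L|$. Interpolation with the case $p=2$ completes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{l:cancel}}
By \eqref{e:line} we have $|\Lambda^s|\lesssim\sum_L|L|\le1$, so we may assume that $s$ is large.

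\emph{Step 1: the estimate without truncation.} We show that
\begin{equation}\label{e:notrunc}
\sum_L\big|\Lambda_{j(L)}(a_0,\dots,a_{i-1},b_L,a_{i+1},\dots,a_{n+1})\big|\lesssim2^{-cs}.
\end{equation}
Choose $\eta$ with $\eta^N=2^{-s/2}$. The cubes outside $\mathcal G$ contribute $O(\eta)$.

For $L\in\mathcal G$, let $\Psi_L$ be the function $T_j^i$ formed with $P_La_l$ in place of each $a_l$. Its Lipschitz constant is $O(\eta^{-N}2^{-j})$. By \eqref{e:atom}, $|\int b_L\Psi_L|\lesssim2^{-s/2}|L|$.

The indicator of a subinterval of $[-1,1]$ differs from one of the functions $\chi$ by $O(\eta)$ in $L^1$. Hence \eqref{e:line} gives
\[ |T_j^i(y)-\Psi_L(y)|\lesssim\eta+\sum_{l\ne i}\int_{\Sp}Y_L(a_l-P_La_l)(y,\theta)\,d\theta . \]
Integrate against $|b_L|$ and sum over $L\in\mathcal G$. Since $\|a_l\|_2\lesssim1$, Lemma \ref{l:micro} and the Cauchy--Schwarz inequality bound the result by $C\eta^{1/2}$. This proves \eqref{e:notrunc}, and with it the lemma for $i=n+1$.

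\emph{Step 2: the truncation.} Let $i\le n$, and let $U_L$ be $T_{j(L)}\vec a$ with $b_L$ in place of $a_i$. We consider only cubes with $j(L)\le0$ and $K_{j(L)}\ne0$, of which there are finitely many. We must show that
\begin{equation}\label{e:trunc}
\int_{Q_0}\sup_k\Big|\sum_{j(L)\ge k}U_L\Big|\lesssim2^{-c's}.
\end{equation}
By \eqref{e:notrunc} and duality, every subfamily $\mathcal F$ satisfies
\begin{equation}\label{e:sub}
\Big\|\sum_{L\in\mathcal F}U_L\Big\|_{L^1(Q_0)}\lesssim2^{-cs}.
\end{equation}

Let $\widehat L$ be the triple of the dyadic cube of side $2^j$ containing $L$. By \eqref{e:line},
\[ |U_L(x)|\lesssim2^{-j}\int_{|x-z|\le2^j}\frac{|b_L(z)|}{|x-z|^{d-1}}\,dz . \]
Thus $U_L$ vanishes off $\widehat L$, and $\|U_L\|_1\lesssim|L|$. For $2^{-s}\le\gamma\le1$, splitting the integral at $|x-z|=\gamma2^j$ gives
\[ |U_L|\le C\gamma^{1-d}2^{-sd}+e_L,\qquad e_L\ge0,\quad\|e_L\|_1\lesssim\gamma|L| . \]

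The triples of dyadic cubes split into $3^d$ families, in each of which two cubes are nested or disjoint \cite{LN}. We may assume that all the $\widehat L$ belong to one of them. List the cubes $L$ in order of nonincreasing size. Define the \emph{rank} of $L$ as the number of cubes $L'$, up to and including $L$ in the list, for which $\widehat{L'}\supset\widehat L$.

For each $x$, the cubes with $x\in\widehat L$ have ranks $1,2,3,\dots$ in the order of the list. At the point $x$, each sum in \eqref{e:trunc} therefore runs over an initial segment of ranks.

Put $A=\lceil\gamma^d2^{sd}\rceil$ and $m_0=\lceil\gamma^{-d-1}\rceil$. Let $\mathcal F_m$ consist of the cubes with rank in $((m-1)A,mA]$, and let $\mathcal F'$ consist of those with rank above $m_0A$. An initial segment is made of whole blocks $\mathcal F_m$ with $m\le m_0$, at most $A$ further cubes, and cubes of $\mathcal F'$. So the supremum in \eqref{e:trunc} is at most
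\[ \sum_{m=1}^{m_0}\Big|\sum_{L\in\mathcal F_m}U_L\Big|+CA\gamma^{1-d}2^{-sd}+\sum_Le_L+\sum_{L\in\mathcal F'}|U_L| . \]
The cubes of $\mathcal F'$ are disjoint and lie in $\{\sum_L\one_{\widehat L}>m_0A\}$. This set has measure at most $3^d2^{sd}/(m_0A)\lesssim\gamma$. By \eqref{e:sub}, the integral in \eqref{e:trunc} is therefore $O(\gamma^{-d-1}2^{-cs}+\gamma)$. We may assume $c\le1$, and we take $\gamma=2^{-cs/(d+2)}$. \qed

\subsection{Proof of Lemma \ref{l:tall}}
By \eqref{e:ray} each term of the sum is $O(|L|)$, so we may assume that $s$ is large. Choose $\eta$ with $\eta^{Nd}=2^{-\eps s/2}$. Then $2^{-s}\le\eta^N$, and the cubes outside $\mathcal G$ contribute $O(\eta)$.

For $y\in L\in\mathcal G$, the positivity of $v$ gives
\[ X_jv(y,\theta)\le2^{-j}\int_{|\tau|\le2\eta2^j}v(y+\tau\theta)\,d\tau+4\sup_{|z-y|\le2^{j+1}}|P_Lv(z)|+Y_L(v-P_Lv)(y,\theta). \]
Since $\eta2^j\ge\ell(L)$, the first term has $L^d(\Sp)$ norm $O(\eta)$ by \eqref{e:ray}.

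For the second term, note that $v\le2^{-\eps s}|u|^d$ because $d\ge2$. The kernel of $P_L$ is at most $C\eta^{-Nd}2^{-jd}(1+2^{-j}|z|)^{-d-1}$. By the first bound in \eqref{e:ray}, the second term is $O(\eta^{-Nd}2^{-\eps s})=O(2^{-\eps s/2})$.

Finally, $\|v\|_d\lesssim1$. By Lemma \ref{l:micro} with $p=d$ and H\"older's inequality, the third terms contribute $O(\eta^{1/d})$ in total. \qed

\section{Proof of Theorem \ref{t:3}}

Let $\mathcal N_\delta u(x)$ be the supremum of the means of $|u|$ over tubes of length $2$ and radius $\delta$ centered at $x$. The Nikodym maximal estimate is
\begin{equation}\label{e:nik}
\|\mathcal N_\delta u\|_d\le C_\eps\delta^{-\eps}\|u\|_d\qquad(0<\delta\le1,\ \eps>0).
\end{equation}

\begin{thmb}
The estimate \eqref{e:nik} holds for $d=2$ {\rm(C\'ordoba \cite{Co})}. In every dimension it follows from \eqref{e:kak} {\rm(Tao \cite{Ta})}.
\end{thmb}

Clearly (b) implies (c). We show that \eqref{e:nik} implies (b) and that (c) implies (a). By Theorem B, this proves Theorem \ref{t:3} and the remaining case $d=2$ of Theorem \ref{t:1}.

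\subsection{The Nikodym estimate implies (b)}
Write $L^p(L^q)$ for $L^p(\R^d;L^q(\Sp))$.

\begin{lemma}\label{l:mixed}
Assume \eqref{e:nik}. Let $1<p,q<\infty$ and $(d-1)/q>(d/p-1)_+$. Then $\|X_ju\|_{L^p(L^q)}\lesssim\|u\|_p$. If $s\ge0$ and $u$ has mean zero on every dyadic cube of side $2^{j-s}$, then
\[ \|X_ju\|_{L^p(L^q)}\lesssim2^{-cs}\|u\|_p . \]
\end{lemma}

\begin{proof}
Assume $j=0$. Let $D_0=P_1$ and $D_k=P_{2^{-k}}-P_{2^{1-k}}$ for $k\ge1$. Let $D_k'$ be similar multipliers with $D_k'D_k=D_k$. We linearize the supremum in $X_0$ and estimate $X_0D_k'$.

This operator is uniformly bounded from $L^1$ to $L^1(L^1)$ and from $L^\infty$ to $L^\infty(L^\infty)$. Put $w_k(z)=2^{kd}(1+2^k|z|)^{-d-1}$. Then $|D_k'u|\lesssim w_k*|u|$, and $w_k*|u|$ varies by a bounded factor on balls of radius $2^{-k}$. Therefore
\[ \sup_\theta X_0D_k'u(y,\theta)\lesssim\mathcal N_{2^{-k}}(w_k*|u|)(y). \]
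By \eqref{e:nik}, the norm from $L^d$ to $L^d(L^\infty)$ is at most $C_\eps2^{\eps k}$.

Interpolation of mixed norms and H\"older's inequality on the sphere give the bound $C_\eps2^{\eps k}$ on the whole region
\[ \{(1/p,1/q)\in[0,1]^2:\ (d-1)/q\ge(d/p-1)_+\}. \]
At $p=q=2$ the norm is $O(2^{-k/4})$ by \eqref{e:smooth}. The given exponents are interior to the region, so one more interpolation gives the norm $O(2^{-ck})$. Hence
\[ \|X_0u\|_{L^p(L^q)}\lesssim\sum_{k\ge0}2^{-ck}\|D_ku\|_p . \]
This proves the first assertion. For the second, the mean zero condition gives $\|D_ku\|_p\lesssim\min\{1,2^{k-s}\}\|u\|_p$.
\end{proof}

Let $\Delta<d-1$. Fix the functions with $p_i=\infty$, and linearize the supremum in $T_\sharp$. The remaining exponents $1/p_i$ range over an open set. By the multilinear Marcinkiewicz theorem \cite{GK}, weak type bounds on an open set of exponents with $1/r=\sum1/p_i$ imply strong type bounds on that set. So it is enough to prove the weak type. By dyadic dilation, it suffices to show that
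\[ |\{T_\sharp\vec a>1\}|\lesssim1\qquad\text{when all }\|a_i\|_{p_i}=1 . \]

Let $O=\bigcup_{p_i<\infty}\{M(|a_i|^{p_i})>1\}$, so that $|O|\lesssim1$. For $p_i<\infty$, let $g_i$ equal $a_i$ off $O$ and equal the mean of $a_i$ on each Whitney cube. For $p_i=\infty$ let $g_i=a_i$. Write
\[ a_i-g_i=b_i=\sum_kB_{i,k}, \]
where $B_{i,k}$ is the part on the Whitney cubes of side $2^k$. Then $\|g_i\|_\infty+\|g_i\|_{p_i}\lesssim1$, and $\sum_k\|B_{i,k}\|_{p_i}^{p_i}\lesssim1$ for $p_i<\infty$.

Expand $T_\sharp\vec a$, and consider the term with $b_i$ for $i\in I$ and $g_i$ for $i\notin I$, where $I\subset\{i:p_i<\infty\}$. If $I$ is empty, apply Section \ref{s:strong} with one $g_i$ in $L^{p_i}$, $p_i<\infty$, and the others in $L^\infty$. Otherwise put $1/\rho=\sum_{i\in I}1/p_i$. If $\rho>1$, the term has bounded $L^\rho$ norm, again by Section \ref{s:strong}.

Suppose that $\rho\le1$. Since $\Delta<d-1$, there are $1<q_i<\infty$ such that
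\[ \frac{d-1}{q_i}>\Big(\frac d{p_i}-1\Big)_+\quad(i\in I),\qquad \sum_{i\in I}\frac1{q_i}\le1 . \]
Let $V_{j,\vec s}$ be the value of $T_j$ on the functions $B_{i,j-s_i}$, $i\in I$, and $g_i$, $i\notin I$. It vanishes off $O$ unless all $s_i\ge0$. Apply \eqref{e:line}, taking for $l$ an index at which $s_i$ is largest. H\"older's inequality and Lemma \ref{l:mixed} give
\[ \|V_{j,\vec s}\|_\rho\lesssim2^{-c\max s_i}\prod_{i\in I}\|B_{i,j-s_i}\|_{p_i}. \]
Since $\rho\le1$ and $\sum_{i\in I}\rho/p_i=1$, H\"older's inequality in $j$ yields
\[ \int_{O^c}\Big(\sum_{\vec s}\sum_j|V_{j,\vec s}|\Big)^\rho\lesssim\sum_{\vec s\ge0}2^{-c\rho\max s_i}\sum_j\prod_{i\in I}\|B_{i,j-s_i}\|_{p_i}^\rho\lesssim1 . \]
Chebyshev's inequality, applied to each of the finitely many terms, completes the proof of (b).

\subsection{Statement (c) implies (a)}
It suffices to prove \eqref{e:kak} for small $\delta$ and for bounded $u\ge0$ supported in $B(0,1)$. Indeed, $\mathcal K_\delta$ is unchanged by translation of $u$, and each tube meets boundedly many cubes of a fixed grid. By rotating $u$, it also suffices to integrate over the directions in one cap.

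We use the notation of Section \ref{s:nec}. Take $a_0=\one_{(-\Gamma)\cap B(0,2C_0)}$ and
\[ a_1(z)=\dots=a_n(z)=\delta^{-d}\int_{B(z,C\delta)}u . \]
Let $x\in\Gamma'$ with $1/\delta\le|x|\le2/\delta$, and let $e=x/|x|$. Choose a tube of direction $e$ that meets $B(0,1)$ and on which the mean of $u$ is at least $\frac12\mathcal K_\delta u(e)$. Choose a point $z\in B(0,1)$ of this tube.

The rays from $x$ through $B(z,\delta)$ have directions in a set of measure at least $c\delta^{2(d-1)}$. Each makes an angle $O(\delta)$ with the tube, so it passes within $O(\delta)$ of every point of the tube in $B(0,1)$. If $C$ is large, these rays satisfy $\int_{\gamma_\theta}a_i\gtrsim\mathcal K_\delta u(e)$ for $i\ge1$. By \eqref{e:lower},
\[ |T\vec a(x)|\gtrsim\delta^{n+2d-1}\,\mathcal K_\delta u(e)^n . \]
Take the $L^{d/n}$ norm over these $x$. Since $\|a_i\|_d\lesssim\|u\|_d$ for $i\geq1$, statement (c) gives
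\[ \|\mathcal K_\delta u\|_{L^d(\Gamma'\cap\Sp)}\le C_n\delta^{-(2d-1)/n}\|u\|_d . \]
As $n$ can be arbitrarily large, \eqref{e:kak} follows. \qed

\end{document}
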